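\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\def\bP{\mathbb{P}}
\def\cA{\mathcal{A}}\def\cF{\mathcal{F}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}\def\cR{\mathcal{R}}
\def\tC{\tilde{C}}\def\tD{\tilde{D}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Exc}{Exc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The tetragonal conjecture for Prym varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Donagi's tetragonal conjecture for every $g\geq 11$: two \'etale double coverings of smooth curves of genus $g$ have isomorphic Prym varieties if and only if they are connected by tetragonal constructions. There is no generality assumption, and we list all the fibers of the Prym map. The bound is sharp, since Verra's plane sextics violate the conjecture in genus $10$.
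\end{abstract}

\maketitle

\section{Introduction}

In \cite{ALN} (see also \cite{Sha}), Auffarth, Lahoz and Naranjo study Prym varieties with a pseudoreflection \emph{of geometric origin}, that is, one induced by an automorphism of the covering. For Jacobians, Torelli's theorem makes such a hypothesis automatic up to sign. For Prym varieties it is a real restriction, because the Prym map
\[\cP_g:\cR_g\to\cA_{g-1},\]
defined on the moduli space of connected \'etale double coverings of smooth curves of genus $g$, is generically injective for $g\geq7$ \cite{FS,Ka} but is never injective. Indeed, Donagi's tetragonal construction attaches to a covering $\tC\to C$ and a map $C\to\bP^1$ of degree $4$ two \emph{partners} with the same Prym variety. The underlying problem is therefore the following:

\medskip
\textbf{Question:} When do two coverings have the same Prym variety?
\medskip

Call two coverings \emph{tetragonally related} if they are connected by a chain of tetragonal constructions. Donagi conjectured that this is the answer (\cite[Conjecture~4.1]{Do81}, \cite[6.5.1]{Do92}). Debarre \cite{De1} proved the conjecture for sufficiently general tetragonal curves of genus at least $13$, and Naranjo \cite{N} described the fiber through a general bielliptic covering of genus at least $10$. On the other hand, Verra \cite{Ve} showed that $\cP_{10}$ has degree two on coverings of plane sextics, which have no $g^1_4$. We prove that the conjecture holds in every higher genus.

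\begin{theorem}\label{main}
Let $g\geq11$. Two elements of $\cR_g$ have isomorphic principally polarized Prym varieties if and only if they are tetragonally related.
\end{theorem}

In fact we find all the fibers. Say that $\tC\to C$ is \emph{of Klein type over $Y$} if $\tC=C_1\times_YC_2$ for two double coverings $C_i\to Y$ with disjoint branch loci, and $C$ is the quotient by the diagonal involution. If $g(Y)\leq2$, let $G(Y)\leq\Aut(Y)$ be the group generated by the involutions with rational quotient. It consists of the automorphisms that act as $\pm1$ on $JY$.

\begin{theorem}\label{fibers}
Let $g\geq11$, and let $\Phi$ be the fiber of $\cP_g$ through $\pi:\tC\to C$.
\begin{enumerate}
\item If $C$ has no map of degree $4$ to $\bP^1$, then $\Phi=\{\pi\}$.
\item If $C$ has such a map and is neither hyperelliptic nor bielliptic, then $\Phi$ consists of $\pi$ and those of its two partners that lie in $\cR_g$.
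\item If $\pi$ is of Klein type over a curve $Y$ of genus $0$ or $1$ and both $C_i\to Y$ are ramified, then $\Phi$ consists of the coverings $C_1\times_Y\varphi^*C_2$, where $\varphi\in G(Y)$ keeps the branch loci disjoint.
\item In the remaining cases $C$ is bielliptic and $\Phi$ has at most two points, which are described in Subsection~\ref{biell}.
\end{enumerate}
\end{theorem}

Part (1) contradicts \cite[Theorem~0.1]{IL}, which asserts non-injectivity at curves of arbitrarily large Clifford index. We locate the error in Remark~\ref{remIL}.

The singularities of the theta divisor $\Xi$ are either stable or exceptional. Welters \cite{W87} proved that, for a general covering of large genus, the translations carrying $\Sing\Xi$ into $\Xi$ form a surface which determines the covering. In Section~\ref{stable} we prove this for the scheme of stable singularities whenever it has the expected dimension, leaving aside hyperelliptic, trigonal and bielliptic curves. So two coverings can share a Prym variety only when some component of $\Sing\Xi$ is excessive, or is stable for one and exceptional for the other. In Section~\ref{sec:fibers} we show that this forces a tetragonal relation. The coverings of Klein type, which are those that appear in \cite{ALN}, need the separate arguments of Section~\ref{klein}. We end with an application to automorphisms in Section~\ref{auts}.

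\section{Preliminaries}

We work over $\mathbb C$, we assume $g\geq11$, and we put $p=g-1$. Line bundles on curves are written additively.

By the Castelnuovo--Severi inequality \cite[Theorem~3.5]{Ac}, the hyperelliptic, trigonal and bielliptic loci are disjoint, and a curve doubly covers a curve of genus $\leq2$ in at most one way. We say that $C$ \emph{satisfies (M)} if it lies in none of these three loci. Such a curve has at most one $g^1_4$.

\subsection{Prym varieties}
Let $\pi:\tC\to C$ be a covering with involution $\iota$ and Prym variety $(P,\xi)$. We recall some results of Mumford \cite{M74}. The line bundles $L$ with $\Nm L=K_C$ and $h^0(L)$ even form a $P$-torsor $P^+$, and the effective ones form a theta divisor $\Xi$. Replacing $L$ by $L+x-\iota x$ changes the parity of $h^0$. The kernel of the Prym--Petri map
\[\mu_L:\textstyle\bigwedge^2H^0(L)\to H^0(K_{\tC})^-,\qquad s\wedge t\mapsto s\,\iota^*t-t\,\iota^*s,\]
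contains a non-zero decomposable vector exactly when $L$ lies in the closed set
\[\Exc=\{\pi^*M+B\in P^+\mid h^0(M)\geq2,\ B\geq0\}.\]
We have $\Sing\Xi=V\cup\Exc$, where $V=\{L\in P^+\mid h^0(L)\geq4\}$. Moreover, $\dim\Sing\Xi\geq p-3$ if and only if $C$ is hyperelliptic.

Near a point $L$ with $h^0(L)=2n$, the divisor $\Xi$ is defined by the Pfaffian of a skew-symmetric matrix of size $2n$ which vanishes at $L$ and whose linear part is dual to $\mu_L$. The Pfaffians of size $2n-2$ define the scheme structure of $V$ \cite{W85,DP}.

The Abel--Prym map $\alpha(x)=(1-\iota)(x-x_0)$ is an embedding if $C$ is not hyperelliptic, and $\alpha_*[\tC]=2\xi^{p-1}/(p-1)!$ \cite[Chapter~12]{BL}. For a subscheme $W\subset P^+$, put
\[T(W)=\{a\in P\mid W+a\subset\Xi\},\qquad\Sigma=\{x+y-\iota x-\iota y\mid x,y\in\tC\}\subset P.\]

An isomorphism of Prym varieties extends to the pairs $(P^+,\Xi)$. The extension commutes with $\iota^*$, which is the symmetry of $\Xi$, and hence with the map $[2]:P^+\to P$, $L\mapsto L-\iota^*L$. So we regard a second covering $\tD\to D$ in the same fiber as a second description of $(P,P^+,\Xi)$, and we write $V_D$, $\Exc_D$, $\Sigma_D$, $\alpha_D$ for its invariants.

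\subsection{The tetragonal construction}\label{tetra}
A \emph{lift} of a divisor $A$ is an effective divisor $B$ with $\Nm B=A$. Two lifts have the same \emph{parity} if they differ in an even number of points. Let $f:C\to\bP^1$ have degree $4$. The lifts of its fibers form a curve $S_1\sqcup S_2\subset\tC^{(4)}$, split according to parity. By \cite[\S2.5]{Do92}, each $(S_i,\iota)$ is an admissible covering of arithmetic genus $2g-1$ with Prym variety $(P,\xi)$, and the construction is symmetric in the three coverings. These are the partners of $\pi$. As usual, a chain of tetragonal constructions may pass through nodal admissible coverings, in which unstable rational components are contracted.

Let $s$ be the homomorphism from the Jacobian of the normalization of $S_i$ to $J\tC$. The four lifts in $S_i$ that contain $x$ add up to $2(x-\iota x)$ plus twice a fiber of $f\pi$. Hence
\begin{equation}\label{sst}
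ss^t=2(1-\iota)=(1-\iota)(1-\iota)^t.
\end{equation}
In particular the cycle defined by $S_i$ in a translate of $P$ has the same degree as $\alpha(\tC)$.

\subsection{Towers of double coverings}\label{towers}
Let $\epsilon:C\to Y$ be a double covering with $\gamma=g(Y)\leq2$. Write $\epsilon_*\cO_C=\cO_Y\oplus\cO_Y(-\delta)$, so that $\deg\delta=g+1-2\gamma$ and $K_C=\epsilon^*(K_Y+\delta)$.

The four points of $\tC$ over a general $y\in Y$ are the vertices of a square whose edges are the lifts of $\epsilon^*y$. Let $\nu:\cN\to Y$ be the smooth curve parametrizing edges (the bigonal construction \cite[\S2.3]{Do92}). Let $B_z$ be the lift given by $z\in\cN$, and put $\beta(z)=B_z-\iota B_z\in P$. If $z,z'$ are the edges at the vertex $x$, then
\begin{equation}\label{vertex}
\beta(z)+\beta(z')=2(x-\iota x).
\end{equation}
The local monodromy at a branch point of $\epsilon$ is a reflection that preserves two edges. This leaves two possibilities.

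\emph{Klein type.} Here $\cN=C_1\sqcup C_2$ and $\tC=C_1\times_YC_2$, with projections $\pi_i$. The covering $\epsilon_i:C_i\to Y$ has involution $\tau_i$ and is given by a line bundle $\delta_i$ of degree $d_i$. We have $\delta=\delta_1+\delta_2$, and we take $d_1\leq d_2$. Let $Q_i$ be the Prym variety of $\epsilon_i$, of dimension $\gamma-1+d_i$. The subvarieties $P_i=\pi_i^*Q_i$ are complementary in $P$, and $\beta(C_i)$ generates $P_i$.

Let $\sigma$ be an involution of $Y$ with rational quotient, and take $f:C\to Y/\sigma$. The lifts made of one edge from $C_1$ and one from $C_2$ form a parity class. Therefore
\begin{equation}\label{move}
C_1\times_Y\sigma^*C_2\ \text{ is a partner of }\ C_1\times_YC_2
\end{equation}
whenever the branch loci of $C_1$ and $\sigma^*C_2$ are disjoint.

\emph{Dihedral type.} Here $\cN$ is irreducible and $Y'=\cN/\iota$ is an \'etale double covering of $Y$. The map $\rho:\cN\to Y'$ has exactly one branch point over each branch point of $\epsilon$. By \eqref{vertex} and a dimension count, $\beta^*$ identifies $H^0(\Omega_P)$ with the anti-invariant forms on $\cN$. These are the sections of a line bundle of degree $g+2\gamma-3$ on the curve $Y'$ of genus $2\gamma-1$.

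\subsection{Curves in abelian varieties}
We write $k*A=A+\dots+A$ ($k$ times). If the curve $A$ generates an abelian variety $Q$, then $\dim k*A=\min(k,\dim Q)$. Applying this to the quotients of $Q$, we see that $k*A$ has finite stabilizer for $k<\dim Q$. The next lemma is a variant of classical arguments on translation manifolds.

\begin{lemma}\label{sums}
Let $A$ be an irreducible curve generating $Q$, and let $1\leq k\leq\dim Q-2$. If $B_1,\dots,B_k$ are irreducible curves and $B_1+\dots+B_k$ is a translate of $k*A$, then each $B_i$ is a translate of $A$.
\end{lemma}

\begin{proof}
Assume $k\geq2$. Near a general point write $\sum b_i=\sum a_j+t$, where the $a_j\in A$ are analytic functions of the $b_i\in B_i$. Denote tangent directions by a bar. The $\bar b_i$ and the $\bar a_j$ span the same subspace of $\bP(T_0Q)$, and the $\bar a_j$ are general points of the non-degenerate Gauss image $\Gamma$ of $A$.

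Suppose that $\bar b_1\notin\Gamma$. With $b_1$ fixed, $k-1$ of the $a_j$ still vary independently. The general position theorem, applied to the projection of $\Gamma$ from $\bar b_1$, shows that $\bar b_1$ lies on a line $\bar a_i\bar a_j$. So a general secant of $\Gamma$ meets the Gauss image $\Gamma_1$ of $B_1$ outside $\Gamma$. Then $\Gamma_1$ is a curve, and the tangents to $\Gamma$ at both ends of the secant lie in the plane spanned by the secant and the tangent to $\Gamma_1$. This is impossible, since $\Gamma$ is not a plane curve.

Thus every $\bar b_i$ lies on $\Gamma$. By general position again, $\bar b_i=\bar a_i$ after renumbering. Hence $a_i$ depends only on $b_i$, and $\sum(b_i-a_i)=t$ forces each $b_i-a_i$ to be constant.
\end{proof}

\begin{lemma}\label{symm}
Let $X,X'$ be smooth curves with involutions $j,j'$. Let $u:X\to Q$ and $u':X'\to Q$ be maps such that $u+uj$ and $u'+u'j'$ are constant. Assume that the Gauss map of $u$ sends $X/j$ birationally onto a curve. Then $u$ is birational onto its image. If $u'(X')$ is a translate of $u(X)$, then $u'=u\phi+\mathrm{const}$ for a map $\phi:X'\to X$ with $\phi j'=j\phi$.
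\end{lemma}

\begin{proof}
Suppose that $u(X)+c=u(X)$, and write $u(x)+c=u(x')$ with $x$ general. The Gauss map gives $x'\in\{x,jx\}$, and $x'=jx$ would make $u$ constant. So $x'=x$ and $c=0$. This proves birationality and gives $\phi$. Finally, $u\phi j'$ and $uj\phi$ differ by a translation preserving $u(X)$, so they are equal.
\end{proof}

The lemma applies to $\beta$ in the dihedral case. It applies to $\alpha$ if $C$ satisfies (M): were the Prym-canonical map not birational, it would have degree $2$ onto a curve of degree $\leq g-1$ in $\bP^{g-2}$, which has genus $\leq1$.

\subsection{Lifts without sections}
For $A=y_1+\dots+y_n$ and $J\subset\{1,\dots,n\}$, put $A_J=\sum_{j\in J}y_j$.

\begin{lemma}\label{rado}
Let $\rho$ be a double covering of curves, $A$ a reduced divisor of degree $n$ disjoint from its branch locus, and $N$ a line bundle. Assume that $h^0(N+\rho^*A)=n$ and $h^0(N+\rho^*A_J)\leq|J|$ for all $J$. Then $h^0(N+B)=0$ for some lift $B$ of $A$.
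\end{lemma}

\begin{proof}
Evaluation at the two points over $y_j$ gives a pair of linear forms on $H^0(N+\rho^*A)$. By hypothesis, any $k$ of these pairs span a space of dimension at least $k$. By Rado's theorem \cite{Ra}, we can choose one form from each pair so as to get a basis. Let $B$ consist of the points not chosen.
\end{proof}

The following consequence is close to the results of \cite{LN} on special subvarieties.

\begin{lemma}\label{dual}
Let $M\in\Pic(C)$, let $A\in|K_C-2M|$ be reduced, and let $a\in P$. Suppose that $\pi^*M+B+a\in\Xi$ for every lift $B$ of $A$ with $\pi^*M+B\in P^+$. Then $\pi^*M+a$ is effective.
\end{lemma}

\begin{proof}
Put $N=\pi^*M+a$ and assume $h^0(N)=0$. Since $K_{\tC}-N-\pi^*A=\iota^*N$, Riemann--Roch gives $h^0(N+\pi^*A)=\deg A$. Taking polar parts embeds $H^0(N+\pi^*A_J)$ in a sum of $|J|$ hyperbolic planes, whose quadratic forms are the residues of the norm. The image is isotropic by the residue theorem, so it has dimension at most $|J|$. Lemma~\ref{rado} gives a lift with $N+B\in P^+\setminus\Xi$, a contradiction.
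\end{proof}

\section{Exceptional singularities}

The estimates in this section go back to Mumford \cite{M74} and Debarre \cite{De1}. We prove them in the form that we need.

\begin{lemma}\label{twoG}
Suppose that $C$ satisfies (M) and has a $g^1_4$, denoted $G$. Then $h^0(2G)=3$, that is, $\dim|K_C-2G|=g-7$. Unless $C$ doubly covers a curve of genus $2$, this system defines a birational map and its base divisor has degree at most $1$.
\end{lemma}

\begin{proof}
Let $r\geq g-7$ be its dimension. Let $H$ be its moving part, of degree $2g-10-b$, and let $k$ be the degree of the map.

If $k\geq3$, then $2g-10\geq3r$ forces $g=11$ and $C$ trigonal. If $k=2$, the image has degree at most $g-5<2r$, hence genus at most $g-5-r$. By (M), $r=g-7$ and this genus is $2$.

If $k=1$, Castelnuovo's lemma gives $h^0(2H)\geq3r\geq3g-21>g$. By Clifford's theorem $\deg H\geq g$, so $h^0(2H)=3g-19-2b$. Hence $r=g-7$ and $b\leq1$.
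\end{proof}

\begin{proposition}\label{exc}
\begin{enumerate}
\item If $\epsilon:C\to Y$ is bielliptic, then all but finitely many points of $\Exc$ have the form $\pi^*\epsilon^*m+B$ with $m\in\Pic^2(Y)$ and $B\geq0$.
\item If $C$ satisfies (M), then $\Exc$ is the union of a set of dimension $\leq g-8$ and of the following sets, of dimension $\leq g-7$:
\begin{align*}
Z&=\{\pi^*G+B\in P^+\mid B\geq0\}&&\text{if $C$ has a $g^1_4$},\\
Z'&=\{\pi^*\epsilon^*m+B\in P^+\mid m\in\Pic^3(Y),\ B\geq0\}&&\text{if $C$ doubly covers $Y$, $g(Y)=2$}.
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
Every point of $\Exc$ is $\pi^*M+B$, where $|M|$ is a base point free pencil of degree $d\leq g-1$ and $\Nm B\in|K_C-2M|$. In case (1), Castelnuovo--Severi shows that $M$ comes from $Y$ unless $d=g-1$, and then $2M=K_C$.

For (2), consider an irreducible $y$-dimensional family of such $M$, with $r=\dim|K_C-2M|\geq0$ constant. It contributes at most $y+r$ to the dimension. The base point free pencil trick gives $y\leq\dim T_MW^1_d=r+2d-g-1$.

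\emph{Step 1: if $K_C-2M=rG+F$ with $F\geq0$ (in particular if $r=0$), then $y+r\leq g-8$.} Indeed, $y\leq\deg F=2g-2-2d-4r$. Adding the two bounds gives $y+r\leq(g-3-r)/2$. This suffices unless $g=11$, $r=0$ and $y=\deg F=4$. In that case the family is dense in $\{M\mid K_C-2M\in W_4\}$, which is irreducible because $H_1(C^{(4)})\to H_1(JC)$ is onto. But this variety contains $\kappa-x-x'$ for an ineffective theta characteristic $\kappa$, which contradicts semicontinuity.

\emph{Step 2: $C$ has no $g^1_4$ and $r\geq1$.} Keem's theorem (\cite[p.~200]{ACGH}, \cite{Ke}) says that for such a curve of genus $g\geq11$ one has $\dim W^s_e\leq e-2s-3$ whenever $s\geq1$ and $e\leq g+s-4$. So $C$ has Clifford index at least $3$. The Clifford index $2g-2-2d-2r$ of $2M$ is even, hence at least $4$, and so $r\leq g-3-d$. Keem's theorem also gives $y\leq d-5$. Thus $y+r\leq g-8$.

\emph{Step 3: $C$ has a $g^1_4$.} The case $M=G$ gives $Z$, so let $M\neq G$. The map $(G,M):C\to\bP^1\times\bP^1$ then has degree $1$ or $2$ onto its image.

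If the degree is $1$, then $|K_C|$ is cut out by the adjoint curves of bidegree $(d-2,2)$. An adjoint curve through two general fibers of $M$ contains the corresponding two lines. So $H^0(K_C-2M)$ consists of the polynomials of degree $d-2$ in the first variable that lie in the conductor, and these are the multiples of a fixed polynomial. Hence Step 1 applies.

If the degree is $2$, then $M=\epsilon^*m$ for a double covering $\epsilon$ of a hyperelliptic curve $Y$ of genus $\gamma\geq2$, and $m$ is a pencil independent of the $g^1_2$. Castelnuovo--Severi and Riemann--Roch give $\deg m=\gamma+1$. Then $|K_C-2M|=\epsilon^*|K_Y+\delta-2m|$. A divisor of the latter system has degree $g-2\gamma-3$ and determines $m$ up to finitely many choices. So the contribution is at most $g-2\gamma-3$, and $\gamma=2$ gives $Z'$.
\end{proof}

If $L\notin\Exc$ and $h^0(L)=2n$, then $\bP(\ker\mu_L)$ misses the Grassmannian, so $\mu_L$ has rank at least $4n-3$. We obtain:

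\begin{corollary}\label{codim}
If $C$ satisfies (M), then $V$ and $\Sing\Xi$ have codimension at least $5$ in $P^+$. The points outside $\Exc$ with $h^0\geq6$ form a set of codimension at least $9$.
\end{corollary}

\begin{lemma}\label{irred}
Suppose that $C$ satisfies (M) and that $\pi$ is not of Klein type over a curve of genus $2$. If a closed $\iota^*$-invariant set contains a $(g-7)$-dimensional component of $\Exc$, then it contains $Z$ or $Z'$.
\end{lemma}

\begin{proof}
Consider first a base point free, birational linear system of degree $n$ and dimension $\geq2$ on the base of a connected \'etale double covering. The monodromy on the $2n$ points over a general member is transitive on the ordered pairs of points with distinct images, because the incidence variety is irreducible. It contains a reflection, given by a simple tangent hyperplane. Hence it contains the Weyl group $W(D_n)$, and the lifts of each parity form an irreducible family.

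The variety of lifts of the members of $|K_C-2G|$ is finite and flat over this system, so all its components dominate. If $C$ does not doubly cover a curve of genus $2$, Lemma~\ref{twoG} now shows that $Z$ is irreducible, or is the union of two irreducible sets exchanged by $\iota^*$. The second case arises from the two lifts of a base point.

It remains to treat the dihedral type with $\gamma=2$. Here $|K_C-2G|=\epsilon^*|\delta-K_Y|$, and $\delta-K_Y$ is very ample. By the first paragraph, the lifts $w_1+\dots+w_n$ of its members to $Y'$ form two irreducible families, with monodromy transitive on the $w_j$. The points of $Z$ come from lifting one of these families further to $\cN$. A loop in which one $w_j$ circles a branch point of $\rho$ changes the choice over $w_j$ alone. So $Z$ is irreducible.

Finally, $Z'$ is parametrized by one parity class of the variety
\[\{(m,z_1,\dots,z_{g-7})\in\Pic^3(Y)\times\cN^{g-7}\mid 2m+\textstyle\sum\nu(z_j)=K_Y+\delta\}.\]
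This variety has two components, because $\nu_*H_1(\cN)$ has index $2$ in $H_1(Y)$. Both parities occur, so $Z'$ is irreducible.
\end{proof}

\section{Stable singularities}\label{stable}

Throughout this section $C$ satisfies (M), so that $\Xi$ is normal.

\begin{theorem}\label{TV}
\begin{enumerate}
\item We have $\Sigma\subset T(V)$. If $V$ has no component of codimension $5$, then it is Cohen--Macaulay of pure codimension $6$ and $T(V)=\Sigma$.
\item Every component of $V$ of codimension $5$ contains a $(g-7)$-dimensional component of $\Exc$.
\end{enumerate}
\end{theorem}

For $a\in P$ put $\cO_a=t_a^*\cO(\Xi)\otimes\cO(-\Xi)$. Let $\cL$ be a Poincar\'e bundle on $\tC\times P^+$, normalized so that its norm is the pullback of $K_C$. Its restrictions $\cL_x$ to $\{x\}\times P^+$ satisfy $\cL_x\otimes\cL_{\iota x}\cong\cO$. Hence $\cL_x\otimes\cL_y\cong\cO_{\pm(x+y-\iota x-\iota y)}$.

Following \cite{M71}, for a sufficiently positive divisor $H$ on $C$ consider the vector bundle $U=\mathrm{pr}_*(\cL(\pi^*H)/\cL(-\pi^*H))$. The sum of the residues of the norm gives it a non-degenerate symmetric form $b$. The subbundles $U_1=\mathrm{pr}_*\cL(\pi^*H)$ and $U_2=\mathrm{pr}_*(\cL/\cL(-\pi^*H))$ are Lagrangian, and
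\[R\,\mathrm{pr}_*\cL=[U_1\to U/U_2]=\cF[-1],\qquad\cF=U/(U_1+U_2).\]
Locally, $\cF$ is the cokernel of the skew-symmetric matrix $\mathsf M$ whose Pfaffian defines $\Xi$. So $\cF$ is a maximal Cohen--Macaulay module on $\Xi$, and it is locally free of rank $2$ on $\Xi\setminus V$.

Over the function field write $u=u_1+u_2$ with $u_i\in U_i$. Then $(u,v)\mapsto b(u_1,v)$ is an alternating pairing on $\cF$ with values in rational functions modulo regular ones. It is given locally by $\mathsf M^{-1}$, so it defines a surjection
\[\lambda:\textstyle\bigwedge^2\cF\to I_V(\Xi)/\cO\subset\cO_\Xi(\Xi),\]
which is an isomorphism outside $V$.

The inclusion $\cL\subset\cL(x)$ gives a section $e_x$ of $\cF\otimes\cL_x^{-1}$. On the fiber $\cF|_L=H^0(K_{\tC}-L)^*$ it is evaluation at $x$, so the $e_x$ span every fiber.

The proof of the next lemma is modeled on the J\'ozefiak--Pragacz resolution of submaximal Pfaffians \cite{JP}.

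\begin{lemma}\label{wedge}
The sheaf $\bigwedge^2\cF$ has local projective dimension at most $5$ on $P^+$. The space $H^0(\bigwedge^2\cF\otimes\cO_a)$ vanishes for $a\notin\Sigma$. For general $a\in\Sigma$ it is spanned by a section $e_x\wedge e_y$, which is non-zero at the generic point of $\Xi$.
\end{lemma}

\begin{proof}
Split $\cF\otimes^{\mathbf L}\cF=\mathbf S\oplus\mathbf A$ into its symmetric and alternating parts. These are complexes of vector bundles in degrees $[-2,0]$, with $\mathcal H^0$ equal to $S^2\cF$ and $\bigwedge^2\cF$ respectively, and with $\mathcal H^{-2}=0$.

The sheaf $\mathcal Tor_1(\cF,\cF)$ is the kernel of $U_1\otimes\cF\to(U/U_2)\otimes\cF$, so it is reflexive on $\Xi$. Outside $V$ it equals $\cF\otimes\cF(-\Xi)$, and the exchange of the two factors acts with an extra sign. Hence $\mathcal H^{-1}(\mathbf S)=\cO_\Xi$, and $\mathcal H^{-1}(\mathbf A)$ is the reflexive hull of $S^2\cF(-\Xi)$.

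The first equality shows that $S^2\cF$ has projective dimension at most $3$. As $V$ has codimension at least $5$, the sheaf $S^2\cF$ has depth at least $2$ along $V$, so it is already reflexive. We obtain distinguished triangles
\[\cO_\Xi[1]\to\mathbf S\to S^2\cF,\qquad S^2\cF(-\Xi)[1]\to\mathbf A\to\textstyle\bigwedge^2\cF.\]
The second one gives the bound on the projective dimension.

Let $\cL_1,\cL_2$ be the pullbacks of $\cL$ to $\tC\times\tC\times P^+$. For any line bundle $N$ on $P^+$, the K\"unneth formula gives
\begin{equation}\label{kunneth}
\mathbb H^i(\cF\otimes^{\mathbf L}\cF\otimes N)=\mathbb H^{i+2}\big(\tC\times\tC,\,R\,\mathrm{pr}_*(\cL_1\otimes\cL_2\otimes N)\big).
\end{equation}
For $N=\cO_a(-\Xi)$ the direct image is concentrated in degree $p$, so $\mathbb H^2(\mathbf S\otimes\cO_a(-\Xi))=0$. Also $H^4(\cO_\Xi\otimes\cO_a(-\Xi))=0$. By the first triangle, $H^2(S^2\cF\otimes\cO_a(-\Xi))=0$. By the second,
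\[\mathbb H^0(\mathbf A\otimes\cO_a)\to H^0(\textstyle\bigwedge^2\cF\otimes\cO_a)\]
is surjective.

Now take $N=\cO_a$. The direct image in \eqref{kunneth} is supported at the pairs $(x,y)$ with $\cL_x\otimes\cL_y\otimes\cO_a$ trivial. There are none if $a\notin\Sigma$. For general $a\in\Sigma$ there are exactly two, $(x,y)$ and $(y,x)$, and $\tC\times\tC\to P$ is an immersion at both. This is because the tangent plane to $\Sigma$ is a general secant of the Prym-canonical curve, which determines $\{\pi x,\pi y\}$.

Near each of the two points, the direct image is the derived pullback of a skyscraper sheaf of length one placed in degree $p$. Its lowest cohomology sheaf is therefore in degree $2$ and has length one. The exchange of factors permutes the two points, so $\dim\mathbb H^0(\mathbf A\otimes\cO_a)=1$. Finally, $e_x\wedge e_y$ is generically non-zero on $\Xi$ because the $e_x$ span.
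\end{proof}

\begin{proof}[Proof of Theorem~\ref{TV}]
(1) For $a\neq0$, the space $H^0(\cO_\Xi(\Xi)\otimes\cO_a)$ is spanned by the equation of $\Xi-a$. For general $a\in\Sigma$ this equation is a multiple of $\lambda(e_x\wedge e_y)$, so it vanishes on $V$. Hence $\Sigma\subset T(V)$.

The associated points of $\bigwedge^2\cF$ have codimension at most $5$. So if $V$ has codimension at least $6$, then $\lambda$ is an isomorphism and $\cO_V$ has projective dimension at most $6$. Moreover, any non-zero $a\in T(V)$ gives a non-zero section of $\bigwedge^2\cF\otimes\cO_a$, so $a\in\Sigma$.

(2) Let $W$ be a component of codimension $5$ for which the assertion fails. By Proposition~\ref{exc} and Corollary~\ref{codim}, the closed set $W'$ of points of $W$ that lie in $\Exc$ or have $h^0\geq6$ has codimension at least $7$ in $P^+$. Put $W^0=W\setminus W'$.

Near $L\in W^0$ the matrix $\mathsf M$ has size $4$. In a basis of $\bigwedge^2\mathbb C^4$ that is orthonormal for the Pfaffian, write $\mathsf M=(f_1,\dots,f_6)$. Five of the $df_i$ are independent at $L$. Hence $V$ is smooth and equal to $W$ near $L$, and $\ker\mu_L$ is a line, which is not isotropic since $L\notin\Exc$.

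Locally, $\bigwedge^2\cF$ is the quotient of $\cO^6$ by $\mathfrak{gl}_4\cdot\mathsf M$. Since $\mathfrak{sl}_4=\mathfrak{so}_6$, this submodule is generated by $\mathsf M$ and the Koszul relations among the $f_i$. Up to a unit, $\lambda$ is $u\mapsto\sum f_iu_i$ modulo $\sum f_i^2$. Thus $\ker\lambda$ is the first Koszul homology of $(f_1,\dots,f_6)$. It is a line bundle on $W^0$, and it maps isomorphically onto the subbundle $\cK\subset\bigwedge^2\cF|_{W^0}$ of linear relations among the $df_i$.

As $\cK$ is nowhere isotropic, there is an orthogonal projection $\bigwedge^2\cF|_{W^0}\to\cK$. For general $x,y$, it sends $e_x\wedge e_y$ to a non-zero section of $\cK\otimes\cO_a$. Extending by zero, we get a non-zero section of $\bigwedge^2\cF\otimes\cO_a$ on $P^+\setminus W'$ supported on $W^0$. It extends to $P^+$, because $\bigwedge^2\cF$ has depth at least $7-5=2$ along $W'$. This contradicts Lemma~\ref{wedge}.
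\end{proof}

The scheme $V$ need not be reduced, so we also require the following lemma.

\begin{lemma}\label{scheme}
Assume that $V$ has codimension $6$, and let $W\not\subset\Exc$ be a component. At the generic point of $W$, the ideal $I_V$ depends only on $\Xi$ and $W$.
\end{lemma}

\begin{proof}
At a general point of $W$ we have $h^0=4$, the divisor $\Xi$ has equation $\theta=\sum f_i^2$, and $I_V=(f_1,\dots,f_6)$. Let $J$ be the ideal of $\Sing\Xi$. We claim that $J$ has odd multiplicity $2m-1$ along $W$ and that $I_V=J+I_W^m$.

This is clear if the $df_i$ are independent. Otherwise $\ker\mu_L$ is a non-isotropic line, and we can choose the orthonormal basis so that $x_i=f_i$ ($i\leq5$) are coordinates and $h=f_6$ has zero differential. Complete them to coordinates $(x,y,w)$ with $W=\{x=y=0\}$, so that $I_V=(x,y^m)$.

The functions $x_i'=\frac12\partial_{x_i}\theta=x_i+h\,\partial_{x_i}h$ lie in $J$, have independent differentials, and generate $I_V$ together with $h$. Modulo $(x')$, the functions $h$ and $\partial_yh$ are unit multiples of $y^m$ and $y^{m-1}$, while the $x_i$ and $\partial_wh$ are divisible by $y^m$. Hence $J=(x',y^{2m-1})$ and $I_V=(x',y^m)$.
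\end{proof}

\section{Coverings of Klein type}\label{klein}

In this section $\pi$ is of Klein type over a curve $Y$ of genus $\gamma\in\{1,2\}$. Then $d_2\geq4$, and $d_2\geq5$ if $\gamma=1$.

Let $q:P\to Q_2$ be the restriction of $\Nm_{\pi_2}$. The identity component of its kernel is $P_1$. Let $\alpha_2:C_2\to Q_2$ be the map $z\mapsto z-\tau_2z$, with image $A_2$, so that $q\alpha=\alpha_2\pi_2+\mathrm{const}$. Lemma~\ref{symm} applies to $\alpha_2$, since $K_Y+\delta_2$ is very ample.

\begin{proposition}\label{recover}
Let $\tD\to D$ be a covering with the same Prym variety, such that $q\alpha_D(\tD)$ is a translate of $A_2$. Then it is isomorphic to $C_1\times_Y\varphi^*C_2$ for some $\varphi\in G(Y)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{symm}, $q\alpha_D=\alpha_2\phi+\mathrm{const}$ for an equivariant map $\phi:\tD\to C_2$. Its degree is $2$, because $\alpha_D(\tD)$ and $\alpha(\tC)$ are homologous. The involution of $\phi$ commutes with the free involution of $\tD$. So $\tD=D_1\times_YC_2$ is of Klein type, where $\epsilon_1':D_1\to Y$ has $2d_1$ branch points.

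The restriction of $\Nm_\phi$ to $P$ is $q$. Taking adjoints, $\phi^*$ and $\pi_2^*$ agree as maps $Q_2\to P$.

If $d_1=0$, the kernel of this map is generated by $\epsilon_2^*\delta_1$. It therefore determines $\delta_1$, and $D_1\cong C_1$ over $Y$.

If $d_1\geq1$, then $\pi_1^*$ identifies $Q_1$, polarized by the theta divisor of $JC_1$, with $(P_1,\xi|_{P_1})$. Under this identification, $JC_1$ is the quotient of $JY\times P_1$ by
\[\{(t,\pi_2^*\epsilon_2^*t)\mid t\in JY[2]\},\]
and its polarization pulls back to $2\Theta_Y\boxtimes\xi$. The same description holds for $JD_1$. So there is a polarized isomorphism $u:JC_1\to JD_1$ with $u\epsilon_1^*=\epsilon_1'^*$. By Torelli's theorem, $\pm u$ is induced by an isomorphism $C_1\to D_1$. This isomorphism commutes with the involutions, and it covers an automorphism of $Y$ that acts as $\pm1$ on $JY$.
\end{proof}

We now define a large stable locus, which for $\gamma=1$ appears in \cite{De2,N}:
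\[X=\{\pi_1^*N_1+\pi_2^*B_2\mid N_1\in\Pic^{d_1+2\gamma+2}(C_1),\ B_2\in C_2^{(d_2-4)},\ \Nm N_1+\Nm B_2=K_Y+\delta\}.\]

\begin{lemma}\label{X}
The set $X$ is $P_1$-invariant, is contained in $V$, and has pure dimension $p-3-\gamma$. The map $[2]$ sends each of its components onto a translate of $P_1+(d_2-4)*\beta(C_2)$.
\end{lemma}

\begin{proof}
For $L\in X$ we have $\Nm L=K_C$ and $h^0(L)\geq h^0(N_1)\geq4$. To check the parity, note that $(\epsilon\pi)_*L=E_1\otimes E_2$, where $E_1=\epsilon_{1*}N_1$ and $E_2=\epsilon_{2*}\cO(B_2)$ have degrees $2\gamma+2$ and $-4$, and $\det E_1+\det E_2=K_Y$.

The tensor product carries a non-degenerate $K_Y$-valued quadratic form. By \cite{M71}, the parity of its $h^0$ does not change when we deform $E_1$, with fixed determinant, to $\ell\oplus\ell'$ with $\deg\ell=\deg\ell'$. The bundles $\ell\otimes E_2$ and $\ell'\otimes E_2$ are Serre dual with $\chi=0$, so $h^0$ is even. The other assertions follow from the definition of $X$.
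\end{proof}

\begin{proposition}\label{TX}
If $\gamma=2$, then $q(T(X))\subset A_2+A_2$.
\end{proposition}

\begin{proof}
Let $a\in T(X)$. Since $X$ is $P_1$-invariant, we may assume that $a=\pi_2^*a_2$ with $a_2\in Q_2$, so that $q(a)=2a_2$. We claim that $a_2+\epsilon_2^*\ell$ is effective for general $\ell\in\Pic^3(Y)$.

Suppose not. Put $n=d_2-4$, and consider the variety of tuples
\[(\ell,B_1,y_1,\dots,y_n)\in\Pic^3(Y)\times C_1^{(d_1)}\times Y^n\quad\text{with}\quad2\ell+\Nm B_1+A=K_Y+\delta,\]
where $A=\sum y_j$. It is irreducible, since the first homology of $C_1^{(d_1)}\times Y^n$ maps onto that of $Y$. Take a general point of it. As $d_1+n=g-7\geq2$, both $\ell$ and $\ell'=\ell+\Nm B_1-\delta_1$ are general in $\Pic^3(Y)$.

Put $N=a_2+\epsilon_2^*\ell$, so that $h^0(N)=0$. The Serre dual of $N+\epsilon_2^*A$ is $\tau_2^*(a_2+\epsilon_2^*\ell')$, which has no sections. Hence $h^0(N+\epsilon_2^*A)=n$.

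By irreducibility and symmetry, $h^0(N+\epsilon_2^*A_J)$ depends only on $|J|$. It is a convex function of $|J|$, as one sees by intersecting the spaces of sections. Hence it is at most $|J|$, and Lemma~\ref{rado} gives a lift $B_2$ of $A$ with $h^0(N+B_2)=0$.

Put $N_1=\epsilon_1^*\ell+B_1$ and $E_2=\epsilon_{2*}(a_2+B_2)$. Then $\ell\otimes E_2$ has no sections, and neither has its Serre dual $\ell'\otimes E_2$. Since $\epsilon_{1*}N_1$ is an extension of $\ell'$ by $\ell$, we get $h^0(\pi_1^*N_1+\pi_2^*B_2+a)=0$. This contradicts $a\in T(X)$ and proves the claim.

The rank two bundle $E=\epsilon_{2*}a_2$ has degree $-d_2\leq-4$, so $\chi(E\otimes\ell)\leq0$. By Raynaud \cite[\S1]{Ray}, a semistable bundle of rank two with $\chi\leq0$ has no sections after a general twist of degree $0$. So $E$ is unstable. Its destabilizing quotient has degree less than $-2$, so the sections of $E\otimes\ell$ come from the destabilizing subbundle, which must have degree at least $-1$. Therefore $a_2+\epsilon_2^*m=z+z'$ for some $m\in\Pic^1(Y)$ and $z,z'\in C_2$. Applying $1-\tau_2$ gives $2a_2=\alpha_2(z)+\alpha_2(z')$.
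\end{proof}

\section{The fibers of the Prym map}\label{sec:fibers}

Tetragonally related coverings have isomorphic Prym varieties by Donagi's theorem. For the converse, let $\tC\to C$ and $\tD\to D$ have the same Prym variety.

We first separate four classes. Hyperelliptic curves are characterized by $\dim\Sing\Xi\geq p-3$. For trigonal curves $P$ is a Jacobian \cite{Re}, so $\dim\Sing\Xi\geq p-4$. The same inequality holds for bielliptic curves (see Subsection~\ref{biell}), but then $P$ is not a Jacobian, by Shokurov's theorem \cite{Sh}: in our range, the Prym variety of a smooth curve is a Jacobian only if the curve is hyperelliptic or trigonal. Under (M) we have $\dim\Sing\Xi\leq p-5$. Hence $C$ and $D$ belong to the same class.

\subsection{The case where \(C\) satisfies (M)}\label{caseM}
Suppose first that one of the coverings, say $\pi$, is of Klein type over a curve of genus $2$. Then $X\subset\Sing\Xi$ has pure dimension $g-6>\dim\Exc_D$, so $X\subset V_D$ and $\Sigma_D\subset T(X)$. By Proposition~\ref{TX}, the surface $q(\Sigma_D)$ equals $A_2+A_2$. By Lemma~\ref{sums}, $q\alpha_D(\tD)$ is a translate of $A_2$. Proposition~\ref{recover} and \eqref{move} show that $\tD\to D$ is $\pi$ or a partner of $\pi$.

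From now on we assume that neither covering is of this type.

\begin{proposition}\label{key}
If $V_D$ contains a $(g-7)$-dimensional component of $\Exc_C$, then $\tD\to D$ is a partner $S_i$ of $\pi$, and $\alpha_D(\tD)$ is a translate of the image of $S_i$.
\end{proposition}

\begin{proof}
By Lemma~\ref{irred}, $V_D$ contains $Z$ or $Z'$. So $\Sigma_D$ lies in $T(Z)$ or in $T(Z')$.

Suppose that $\Sigma_D\subset T(Z')$. Then $\pi$ is of dihedral type over a curve $Y$ of genus $2$. Let $a\in\Sigma_D$. By Lemma~\ref{dual}, $a+\pi^*\epsilon^*m$ is effective for all $m\in\Pic^3(Y)$. Since $\deg\delta>6$, we have $|\epsilon^*2m|=\epsilon^*|2m|$, so a divisor in this class is a sum of six edges. Thus $2a=\sum_{j=1}^6\beta(z_j)$, and the divisor $\sum z_j$ moves in a family of dimension at least $2$ as $m$ varies.

Write $\sum z_j=B+\rho^*F$, where $B$ contains no fiber of $\rho$. Then $\rho$ embeds $B$ in $Y'$, where it imposes independent conditions on a line bundle of degree $g+1$, because $g(Y')=3$. So the sum map defined by $\beta$ is unramified at $B$, and $2a$ determines $B$ up to finitely many choices. Hence $\deg F\geq2$ and $2a\in2*\beta(\cN)$.

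By Lemma~\ref{sums}, the image of $\alpha_D(\tD)$ under multiplication by $2$ is a translate of $\beta(\cN)$. This is absurd, because their Gauss images are birational to $D$ and $Y'$ respectively.

Therefore $\Sigma_D\subset T(Z)$. By Lemma~\ref{dual}, $a+\pi^*G$ is effective for all $a\in\Sigma_D$. Since $h^0(2G)=3$, each member of $|2G|$ is a sum of two members of $|G|$. So $\Sigma_D+\pi^*G$ is the sum of the images of two components of $S_1\sqcup S_2$. By Lemma~\ref{sums}, a component $S'$ of the normalization of, say, $S_1$ maps onto a translate of $\alpha_D(\tD)$.

By \eqref{sst}, $S_1$ and $\alpha_D(\tD)$ have the same degree. So $S'\cong\tD$, and the other components of $S_1$ are contracted. Hence $\iota$ preserves $S'$, and by Lemma~\ref{symm} it induces the involution of $\tD$. Thus $S'\to\bP^1$ factors through $D$. Since $D$ has gonality at least $4$, this map has degree $8$, so $S_1$ is irreducible. Finally $S_1$ is smooth, because its normalization embeds in $\Pic^4(\tC)$.
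\end{proof}

Assume now that the hypothesis of Proposition~\ref{key} fails both for $(C,D)$ and for $(D,C)$. A component of $V_C$ of codimension $5$ is too large to lie in $\Exc_D$, so it would lie in $V_D$. By Theorem~\ref{TV}(2) there is no such component, and likewise for $V_D$. So both schemes are Cohen--Macaulay of codimension $6$.

A component $W$ of $V_D$ is not contained in $\Exc_C$, so it is a component of $V_C$. Consequently it is not contained in $\Exc_D$ either. By Lemma~\ref{scheme}, $V_C$ and $V_D$ agree at the generic point of $W$. As $V_D$ has no embedded points, it is a subscheme of $V_C$. Therefore
\[\Sigma_C=T(V_C)\subset T(V_D)=\Sigma_D.\]
By Lemmas~\ref{sums} and~\ref{symm}, the two Abel--Prym curves are translates of each other and the coverings are isomorphic.

Since being a partner is a symmetric relation and the $g^1_4$ is unique, this proves Theorem~\ref{fibers}(1) and (2) under (M).

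\subsection{The bielliptic case}\label{biell}
Put $n=g-5=p-4$. By Corollary~\ref{codim}'s rank estimate, which holds for any curve, every $n$-dimensional component of $\Sing\Xi$ lies in $\Exc$. By Proposition~\ref{exc}(1), such a component consists of bundles
\[\pi^*\epsilon^*m+B_{z_1}+\dots+B_{z_n},\qquad2m+\textstyle\sum\nu(z_j)=\delta.\]
These are parametrized by an \'etale covering of $\cN^n$. Hence the image of the component under $[2]$ is
\begin{equation}\label{list}
k*\beta(C_1)+(n-k)*\beta(C_2)\ \text{ for some $k$ (Klein)},\qquad n*\beta(\cN)\ \text{ (dihedral)}.
\end{equation}
Such components exist. For the Klein type this is Lemma~\ref{X}. For the dihedral type it holds because both parities occur.

\emph{Klein type with $d_1\geq1$.} The set $P_1+(d_2-4)*\beta(C_2)$ is a translate of a member of the list \eqref{list} for $D$. The identity component of its stabilizer is $P_1$, which is neither $0$ nor $P$. In the list for $D$, this can only happen if $D$ is of Klein type and, after renumbering, $\beta(D_1)$ generates $P_1$.

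Applying $q$, we see that $(d_2-4)*q\beta(C_2)$ and $(d_2-4)*q\beta(D_2)$ are translates. By Lemma~\ref{sums}, so are $q\beta(C_2)$ and $q\beta(D_2)$. By \eqref{vertex}, the curves $q\alpha_D(\tD)$ and $A_2$ become translates after multiplication by $2$. Being irreducible, they are translates already. Proposition~\ref{recover} gives $\tD\cong C_1\times_Y\varphi^*C_2$ with $\varphi\in G(Y)$.

Each $\varphi\in G(Y)$ is an involution with rational quotient or a product of two such involutions, one of which may be chosen general. So by \eqref{move} all these coverings are tetragonally related to $\pi$.

\emph{The remaining coverings.} Now each of the two coverings is dihedral, or of Klein type with $d_1=0$. To $\pi$ we attach a double covering $\rho:N\to E$ of an elliptic curve, with $2g-2$ branch points, and a point $\tau\in JE$ of order two:
\begin{itemize}
\item in the Klein case, $\rho=\epsilon_2$ and $\tau=\delta_1$;
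\item in the dihedral case, $\rho$ is $\cN\to Y'$, and $\tau$ is the translation with quotient $Y$.
\end{itemize}
Conversely, $(\rho,\tau)$ determines one covering of Klein type. It also determines the dihedral covering $\{z+z'\in N^{(2)}\mid\rho(z')=\rho(z)+\tau\}$, which lies in $\cR_g$ when no two branch points of $\rho$ differ by $\tau$. We claim that these one or two coverings form the fiber.

By \eqref{list} and Lemma~\ref{sums}, the Prym variety determines $\beta(N)$ up to translation. By Lemma~\ref{symm} it determines $\rho$ and $\beta_*:JN\to P$. Let $s:JN\to J\tC$ be induced by $z\mapsto B_z$. On the Prym variety $Q$ of $\rho$ we have $\beta_*=2s$, so $s|_Q$ is determined too.

Now $\rho^*JE[2]\subset Q$. The map $s\rho^*$ equals $\pi^*\epsilon^*$ in the Klein case. In the dihedral case it equals $\pi^*\epsilon^*\Nm_{E/Y}$, and $\pi^*\epsilon^*$ is injective. In both cases its kernel is $\{0,\tau\}$. Hence the Prym variety determines $(\rho,\tau)$.

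It remains to connect the two coverings, as in \cite[\S3]{Do92} and \cite{N}. Take a general involution $\sigma$ of $E$ with rational quotient, and put
\[S_\sigma=\{z+z'\in N^{(2)}\mid\rho(z')=\sigma\rho(z)\}.\]
This smooth curve has genus $2g-3$. Its involution has four fixed points, one over each fixed point $e$ of $\sigma$. Let $\overline S_\sigma$ be obtained by gluing the points over $e$ and $e+\tau$.

For the dihedral covering and the map $C\to E/\langle\sigma,\tau\rangle$, the assignment $z+z'\mapsto B_z+B_{z'}$ sends $\overline S_\sigma$ birationally onto a partner. It is an isomorphism, since the arithmetic genera agree.

For the Klein covering and the map $C\to E/\sigma$, the second partner is the union of $S_\sigma$ and two lines, which parametrize pairs of points of $C_1$. Each line meets $S_\sigma$ at the points over some pair $\{e,e+\tau\}$, because $JC_1[2]$ maps onto $\{0,\tau\}$. Contracting the lines gives $\overline S_\sigma$. So the two coverings are tetragonally related.

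\subsection{The trigonal case}
By Recillas' construction (\cite{Re}, \cite[\S2.4]{Do92}), the covering is equivalent to a curve $C'$ of genus $g-1$ with a map of degree $4$ to $\bP^1$ having no fiber of the form $2x+2y$, and $(P,\xi)\cong JC'$. Torelli's theorem determines $C'$.

Since $g(C')\geq10$, two different maps of degree $4$ would factor through a common double covering, by Castelnuovo--Severi. They would then have fibers of the form $2x+2y$. So the fiber of $\cP_g$ is a single point.

\subsection{The hyperelliptic case}
Here $\pi$ is of Klein type over $\bP^1$, and $(P,\xi)\cong JC_1\times JC_2$ \cite{M74}. Unique factorization of principally polarized abelian varieties and Torelli's theorem determine each $C_i\to\bP^1$ up to an automorphism of $\bP^1$. So the fiber consists of the coverings $C_1\times_{\bP^1}\varphi^*C_2$ with $\varphi\in\mathrm{PGL}_2$ keeping the branch loci disjoint.

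Every element of $\mathrm{PGL}_2$ is a product of two involutions. So, from any of these coverings, two steps \eqref{move} reach a dense open set of positions $\varphi$. Any two dense open sets meet, and hence all these coverings are tetragonally related. This completes the proof of Theorems~\ref{main} and~\ref{fibers}.\qed

\section{Automorphisms of geometric origin}\label{auts}

The argument of Subsection~\ref{caseM} keeps track of the given isomorphism. It therefore measures how restrictive the hypothesis of \cite{ALN} is.

\begin{corollary}
Let $g\geq11$, and suppose that $C$ is neither trigonal nor a double covering of a curve of genus at most $2$. Then the automorphisms of geometric origin form a subgroup of index at most $3$ in $\Aut(P,\xi)$. If $C$ has no $g^1_4$, they form the whole group.
\end{corollary}

\begin{proof}
Use $\varphi\in\Aut(P,\xi)$ to regard $\pi$ as a second description of $P$. By \eqref{sst}, the symmetry of the tetragonal construction is compatible with the maps to $P$. So Subsection~\ref{caseM} shows that $\varphi\alpha(\tC)$ is a translate of $\alpha(\tC)$, or of the image of $S_1$ or $S_2$. By Lemma~\ref{symm}, the stabilizer of the translation class of $\alpha(\tC)$ consists of the automorphisms of geometric origin.
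\end{proof}

\begin{rem}\label{remIL}
In \cite{IL} the tetragonal construction is applied to a tower $\tC\to C\to Y$, where $f:C\to Y$ is simply ramified of degree $4$ and $Y$ has any genus. It gives a tower $\pi':\tD\to D$, $f':D\to Y$, and an isogeny $s:P_D\to P_C$ with $s^*\xi_C=4\xi_D$. Section~3 of that paper concludes that $s$ kills $P_D[2]$ and so is twice an isomorphism. However, the equality only shows that $\ker s$ is a maximal isotropic subgroup of $P_D[4]$.

In fact, $s(\pi'^*u)=\pi^*f^*\Nm_{f'}(u)$ for $u\in JD[2]$. If $g(Y)>0$, this is non-zero for some $u$ with $\pi'^*u\in P_D$, because $f'^*$ and $\pi^*f^*$ are injective under the hypotheses of \cite{IL}. So $s$ is not divisible by $2$, and the construction yields only an isogeny.
\end{rem}

\begin{thebibliography}{ACGH85}

\bibitem[Acc94]{Ac} R.~D.~M. Accola. \emph{Topics in the theory of Riemann surfaces}. Lecture Notes in Math. 1595, Springer, 1994.

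\bibitem[ACGH85]{ACGH} E. Arbarello, M. Cornalba, P.~A. Griffiths, and J. Harris. \emph{Geometry of algebraic curves I}. Springer, 1985.

\bibitem[ALN24]{ALN} R. Auffarth, M. Lahoz, and J.~C. Naranjo. Pseudoreflections on Prym varieties. arXiv preprint, 2024.

\bibitem[BL04]{BL} C. Birkenhake and H. Lange. \emph{Complex abelian varieties}. Second edition, Springer, 2004.

\bibitem[Deb88a]{De1} O. Debarre. Sur les vari\'et\'es de Prym des courbes t\'etragonales. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 21:545--559, 1988.

\bibitem[Deb88b]{De2} O. Debarre. Sur les vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier en codimension 3. \emph{Duke Math. J.}, 57:221--273, 1988.

\bibitem[DP95]{DP} C. De Concini and P. Pragacz. On the class of Brill--Noether loci for Prym varieties. \emph{Math. Ann.}, 302:687--697, 1995.

\bibitem[Don81]{Do81} R. Donagi. The tetragonal construction. \emph{Bull. Amer. Math. Soc.}, 4:181--185, 1981.

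\bibitem[Don92]{Do92} R. Donagi. The fibers of the Prym map. \emph{Contemp. Math.}, 136:55--125, 1992.

\bibitem[FS82]{FS} R. Friedman and R. Smith. The generic Torelli theorem for the Prym map. \emph{Invent. Math.}, 67:473--490, 1982.

\bibitem[IL12]{IL} E. Izadi and H. Lange. Counter-examples of high Clifford index to Prym--Torelli. \emph{J. Algebraic Geom.}, 21:769--787, 2012. arXiv:1001.3610.

\bibitem[JP78]{JP} T. J\'ozefiak and P. Pragacz. Syzygies de pfaffiens. \emph{C. R. Acad. Sci. Paris}, 287:89--91, 1978.

\bibitem[Kan83]{Ka} V. Kanev. The global Torelli theorem for Prym varieties at a generic point. \emph{Math. USSR Izv.}, 20:235--258, 1983.

\bibitem[Kee90]{Ke} C. Keem. On the variety of special linear systems on an algebraic curve. \emph{Math. Ann.}, 288:309--322, 1990.

\bibitem[LN13]{LN} M. Lahoz and J.~C. Naranjo. Theta-duality on Prym varieties and a Torelli theorem. \emph{Trans. Amer. Math. Soc.}, 365:5051--5069, 2013.

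\bibitem[Mum71]{M71} D. Mumford. Theta characteristics of an algebraic curve. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 4:181--192, 1971.

\bibitem[Mum74]{M74} D. Mumford. Prym varieties I. In \emph{Contributions to analysis}, pages 325--350. Academic Press, 1974.

\bibitem[Nar92]{N} J.~C. Naranjo. Prym varieties of bi-elliptic curves. \emph{J. Reine Angew. Math.}, 424:47--106, 1992.

\bibitem[Rad42]{Ra} R. Rado. A theorem on independence relations. \emph{Quart. J. Math.}, 13:83--89, 1942.

\bibitem[Ray82]{Ray} M. Raynaud. Sections des fibr\'es vectoriels sur une courbe. \emph{Bull. Soc. Math. France}, 110:103--125, 1982.

\bibitem[Rec74]{Re} S. Recillas. Jacobians of curves with $g^1_4$'s are the Pryms of trigonal curves. \emph{Bol. Soc. Mat. Mexicana}, 19:9--13, 1974.

\bibitem[Sha26]{Sha} A. Shatsila. A note on smooth quotients of Prym varieties. arXiv:2608.18000, 2026.

\bibitem[Sho81]{Sh} V.~V. Shokurov. Distinguishing Prymians from Jacobians. \emph{Invent. Math.}, 65:209--219, 1981.

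\bibitem[Ver04]{Ve} A. Verra. The Prym map has degree two on plane sextics. In \emph{The Fano Conference}, pages 735--759. Univ. Torino, 2004.

\bibitem[Wel85]{W85} G.~E. Welters. A theorem of Gieseker--Petri type for Prym varieties. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 18:671--683, 1985.

\bibitem[Wel87]{W87} G.~E. Welters. Recovering the curve data from a general Prym variety. \emph{Amer. J. Math.}, 109:165--182, 1987.

\end{thebibliography}
\end{document}
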